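\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Kc}{\mathcal K}
\newcommand{\K}{\mathsf K}
\newcommand{\flux}{\mathfrak f}
\newcommand{\Gin}{\Gamma_{\mathrm{in}}}
\newcommand{\Gout}{\Gamma_{\mathrm{out}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

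\title[Self-excited time-periodic solutions for FSI]{Self-excited time-periodic
solutions for the interaction of an incompressible fluid with a linear Koiter type
shell under a constant pressure drop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A steady flow through an elastic tube can make the tube oscillate. We prove this for
the three dimensional Navier--Stokes equations in a tube of arbitrary finite length,
whose wall is a clamped and undamped linear Koiter shell. The fluid domain is an
unknown. The only driving is a time-independent difference of dynamic pressure
between the two ends. If the wall is sufficiently thin and heavy, the steady flow
loses stability at a critical pressure drop, and non-stationary time-periodic
solutions bifurcate from it. No spectral hypothesis is assumed and no numerical
computation is used. The oscillations occur at arbitrarily small Reynolds numbers,
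at which every time-periodic flow through the rigid tube is steady.
\end{abstract}

\maketitle

\section{Introduction}

A fluid that is pushed steadily through a soft tube can set the tube in periodic
motion. This is seen in the Starling resistor experiment, and it is thought to cause
wheezing and other physiological sounds \cite{GJ,HH}. In such an experiment the data
do not depend on time, and the system selects its own frequency. One speaks of
\emph{self-excited oscillations} or \emph{flutter}. In this work we show that the
Navier--Stokes equations coupled to an elastic shell possess such motions.

The Cauchy problem for a viscous fluid bounded by a thin elastic structure is well
developed. Weak solutions were constructed for plates in \cite{Gr}, for linear Koiter
shells in \cite{LR} and for nonlinear ones in \cite{MuS}. Muha and \v Cani\'c
\cite{MC1,MC2} treated elastic tubes driven by dynamic pressure data. For strong
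solutions without structural damping see \cite{BT,BMSS}.

Time-periodic solutions have been studied under \emph{time-periodic forcing}.
M\^{\i}ndril\u a and Schwarzacher obtained weak solutions for plates \cite{MS1}, and
for linear Koiter shells with dynamic pressure conditions \cite{MS2}. Further results
concern strong solutions \cite{Ca,BMR}, compressible fluids \cite{KMNT} and nonlinear
Koiter plates \cite{Mi}. Our starting point is \cite{MS2}, which asks under which
conditions periodic motions occur and names flutter among its motivations. The period
in all these theorems is that of the data. For constant data their conclusions are
already met by a steady state, so they do not detect flutter.

Self-excited oscillations of tubes and channels have been analysed by formal
asymptotics and by computation, see \cite{JH,WHJW} and the surveys \cite{GJ,HH}.
Kumaran \cite{Ku} found linear instabilities at zero Reynolds number for infinite
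tubes with gel walls. The closest rigorous results are the Hopf bifurcation theorems
of Galdi \cite{Ga} and of Bonheure, Galdi and Gazzola \cite{BGG} for a spring-mounted
\emph{rigid} body. There the crossing of the imaginary axis by an eigenvalue is a
hypothesis. Without an elastic structure, spectral conditions have been verified with
computer assistance \cite{AK}, and for travelling waves in translation invariant
geometries \cite{LWZ,AW}. We know of no earlier proof of self-excited oscillations for
a viscous fluid in an elastic vessel. Our main result, Theorem~\ref{thm:main}, adds to
this picture in two ways.
\begin{itemize}
\item It produces non-stationary periodic solutions of the full moving boundary problem
from \emph{constant data}, in a finite tube, for an open set of material parameters.
The loss of stability is part of the conclusion.
\item The oscillations are \emph{caused by the interaction}. With the same fluid and
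the same pressure drop, a rigid tube admits none.
\end{itemize}

\subsection{The model}
We use the system of \cite{MS2} without external forces, in the cylindrical geometry
of \cite{MC2}.

\subsubsection*{The geometric setting}
The radius of the tube is the unit of length. We write points as
$(x,y)\in\R\times\R^2$ and put $r=|y|$, $e_r=(0,y/r)$. The reference domain is
$\Omega=\{0<x<\ell,\ r<1\}$. Its boundary consists of the wall $M=\{r=1\}$, the inlet
$\Gin=\{x=0\}$ and the outlet $\Gout=\{x=\ell\}$. We set $\Gamma_p=\Gin\cup\Gout$. The
wall is displaced by $\eta e_r$ and is clamped at both ends. The fluid fills
\[
\Omega_\eta=\{0<x<\ell,\ r<1+\eta\},
\]
whose outer normal is $\nu$. We call a function or a vector field \emph{symmetric} if
it is invariant under the action of $O(2)$ on $y$. Thus $\eta=\eta(x)$ and
$v=v_x(x,r)e_x+v_r(x,r)e_r$. Primes denote derivatives of functions of one variable.

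\subsubsection*{The Koiter elastic energy}
In axial and angular coordinates, the linearized changes of metric and of curvature
are $\mathbb G=\diag(0,\eta)$ and $\mathbb R^\sharp=\nabla^2\eta-\diag(0,\eta)$. For a
shell of thickness $h$ with isotropic elasticity tensor $\mathbb E$, the energy is
\cite{Ci,MS2}
\[
K(\eta)=\frac h2\int_M\mathbb E\,\mathbb G:\mathbb G\,dA
+\frac{h^3}{6}\int_M\mathbb E\,\mathbb R^\sharp:\mathbb R^\sharp\,dA .
\]
Put $A=\mathbb E^{1111}=\mathbb E^{2222}>0$ and $\sigma=\mathbb E^{1122}/A\in[0,1)$.
For symmetric $\eta$ the $L^2$ gradient of $K$ is
\[
K'(\eta)=\beta\,(\eta''''-2\sigma\eta''+\Lambda\eta),\qquad
\beta=\frac{Ah^3}{3},\qquad \Lambda=1+\frac{3}{h^2}.
\]
We write $\Kc(\eta,\xi)=\beta^{-1}\langle K'(\eta),\xi\rangle$.

\subsubsection*{The equations}
Let $\rho_f$ and $\mu$ be the density and the viscosity of the fluid, and let $\rho_S$
be the density of the shell. We measure pressure in units of $\beta$ and time in units
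of $\mu/\beta$, and we set
\[
\varrho=\frac{\rho_f\beta}{\mu^2},\qquad m=\frac{\rho_Sh\beta}{\mu^2}.
\]
With $Du=\frac12(\nabla u+\nabla u^T)$ and $\mathbb T(u,p)=2Du-p\,\mathbb I$, the
system reads
\begin{equation}\label{eq:sys}
\begin{cases}
\varrho(\partial_tu+u\cdot\nabla u)=\dv\mathbb T,\qquad \dv u=0&\text{in }\Omega_{\eta(t)},\\
u\times\nu=0,\qquad p+\frac\varrho2|u|^2=P&\text{on }\Gin,\\
u\times\nu=0,\qquad p+\frac\varrho2|u|^2=0&\text{on }\Gout,\\
u=\partial_t\eta\,e_r,\qquad
m\,\partial_t^2\eta+\beta^{-1}K'(\eta)=-J_\eta\,\mathbb T\nu\cdot e_r&\text{on }M,\\
\eta=|\nabla\eta|=0&\text{on }\partial M .
\end{cases}
\end{equation}
In the fourth line the fluid quantities are evaluated on the deformed wall, and
$J_\eta$ is its area element. The pressure drop $P$ is a \emph{constant}.

\subsection{Main results}
Solutions are understood in the sense of Definition~\ref{def:sol}. Velocities on
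different domains are compared after the pull-back by $(x,y)\mapsto(x,(1+\eta)y)$.

\begin{theorem}\label{thm:main}
Let $\ell>0$ and $\sigma\in[0,1)$. There are $P_1>0$ and $\delta>0$, depending only on
$\ell$ and $\sigma$, such that the following holds whenever
\begin{equation}\label{eq:regime}
0<\varrho\le\delta,\qquad \Lambda\ge1/\delta,\qquad m\ge\Lambda/\delta .
\end{equation}
\begin{enumerate}
\item[(a)] \emph{Loss of stability.} System \eqref{eq:sys} has an analytic branch
$(u_P,\eta_P)$, $0\le P\le P_1$, of symmetric steady solutions that starts at the state
of rest. There is $P_*\in(0,P_1)$ such that the linearization in the class of symmetric
perturbations has no eigenvalue with positive real part for $P\le P_*$. For $P>P_*$
close to $P_*$ it has non-real eigenvalues with positive real part.
\item[(b)] \emph{Self-excited oscillations.} There are $\omega_*,\varepsilon_0,C>0$ with
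the following property. For each $\varepsilon\in(0,\varepsilon_0)$ there are
$P_\varepsilon\in(0,P_1)$, $\omega_\varepsilon>0$ and a symmetric solution
$(u^\varepsilon,\eta^\varepsilon)$ of \eqref{eq:sys} with $P=P_\varepsilon$, which is
$2\pi/\omega_\varepsilon$-periodic in time and for which $\eta^\varepsilon$ is not
constant in time. It is real analytic in time with values in $H^1\times H^2_0$, and
\[
C^{-1}\varepsilon\le\sup_{t\in\R}\big(\|u^\varepsilon(t)-u_{P_\varepsilon}\|_{H^1}
+\|\eta^\varepsilon(t)-\eta_{P_\varepsilon}\|_{H^2}\big)\le C\varepsilon .
\]
Moreover $(\omega_\varepsilon,P_\varepsilon)\to(\omega_*,P_*)$ as $\varepsilon\to0$.
\item[(c)] \emph{The rigid tube.} If the shell is replaced by the rigid wall
$\eta\equiv0$, then for $0\le P\le P_1$ every time-periodic flow, symmetric or not, is
steady.
\end{enumerate}
\end{theorem}

\begin{remark}[On the parameters]
Fix any fluid, any elasticity tensor and any length. Then \eqref{eq:regime} holds for
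all small $h$, provided that $\rho_S\ge C\mu^2A^{-1}h^{-6}$ with $C=C(\ell,\sigma)$.
Alternatively, fix a thin wall. Then \eqref{eq:regime} asks for
\[
\rho_f\beta/\delta\le\mu^2\le\delta\rho_Sh\beta/\Lambda ,
\]
which is a non-empty range of viscosities once $\rho_f/\rho_S$ is small. So the theorem
describes a light fluid in a thin tube. The physical pressure drop $\beta P_*$ is at most
$P_1Ah^3/3$. The Reynolds number is at most of order $\varrho P_1$, and it can be made
arbitrarily small.
\end{remark}

\begin{remark}[Non-uniqueness]
Constant data are periodic with every period. For $P=P_\varepsilon$ the time-periodic
problem with period $2\pi/\omega_\varepsilon$ has a steady solution and, by time
translation, a circle of non-steady ones. Hence a small Reynolds number does not imply
uniqueness of time-periodic solutions, as it does in the rigid tube.
\end{remark}

\begin{remark}[Limitations]
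We do not determine the sign of $P_\varepsilon-P_*$, nor whether it vanishes, and we do
not study the stability of the periodic orbits. Non-symmetric perturbations might grow
already below $P_*$. The theorem does not cover comparable densities at large Reynolds
number, where the mechanism of \cite{JH,WHJW} operates.
\end{remark}

\subsection{Mathematical strategy and technical novelties}
A static deformation of the wall changes the force that the flow exerts on it. To first
order this change is $-PN\eta$ with a non-symmetric operator $N$. Flutter of a heavy
structure is expected when the total stiffness has non-real eigenvalues. This is the
classical coalescence of modes in aeroelasticity \cite{Bo}. We turn it into a proof as
follows.
\begin{enumerate}
\item \textbf{We compute $N$.} It is a positive multiple of $\partial_x$, up to a bounded
operator.
\item \textbf{We find a non-real eigenvalue by a trace argument.} If the spectrum of
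$\partial_x^4-2\sigma\partial_x^2+PN$ were real for all $P$, the biharmonic heat kernel
would be non-negative, which is false.
\item \textbf{We use the thinness of the shell.} The large membrane term $\Lambda\eta$
only shifts this spectrum, but it keeps the steady deformation small. It also prevents
eigenvalues from crossing through zero.
\item \textbf{We prove a resolvent estimate of parabolic strength for the fluid}, although
the shell is undamped. It closes the quasilinear problem in the natural space
$H^1\times H^2_0$, so no regularity theory at the edges of the tube is needed. For
resolvent estimates in a related problem see \cite{BT}.
\item \textbf{We obtain the periodic orbits by a degree argument}, following the idea of
Alexander and Yorke \cite{AY} and of Ize \cite{Iz}. It needs neither simple eigenvalues
nor non-resonance. It also needs only continuity with respect to the frequency. This
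matters, because differentiating the hyperbolic shell equation in the frequency loses
derivatives.
\end{enumerate}

\subsection{Overview of the paper}
Section~\ref{sec:prelim} contains the function spaces, the topological tool, the notion
of solution and the transformation to the fixed domain. Section~\ref{sec:lin} treats the
steady flow and the linearized problem. Its key statements are
Propositions~\ref{prop:nonreal} and~\ref{prop:res}. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Function spaces}
We identify symmetric functions on $M$ with functions on $(0,\ell)$ and write
$(\cdot,\cdot)_M$ for the product of $L^2(M)$. The operator
$\K=\partial_x^4-2\sigma\partial_x^2$ with domain $H^4\cap H^2_0(0,\ell)$ is self-adjoint
and positive, and its inverse is compact. For symmetric functions
$\Kc(\eta,\xi)=((\K+\Lambda)\eta,\xi)_M$. For $|s|\le2$ let $\Hs^s$ be the Hilbert scale
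with norm $|\eta|_s=\|\K^{s/4}\eta\|_{L^2(M)}$. Then $\Hs^2=H^2_0$ and
$\Hs^1=[H^2_0,L^2]_{1/2}=H^1_0$, see \cite[Chapter~1]{LM}. Put $k_j=j\pi/\ell$. By
interpolation and duality,
\begin{equation}\label{eq:sine}
|\xi|_s^2\simeq\sum_{j\ge1}j^{2s}|\xi_j|^2\qquad\text{for }
\xi=\sum_{j\ge1}\xi_j\sin k_jx,\quad |s|\le1 .
\end{equation}

Let $H$ be the space of symmetric fields in $L^2(\Omega;\R^3)$, with product
$(\cdot,\cdot)$ and norm $\|\cdot\|$. Let
\[
V(\Omega_\eta)=\{v\in H^1(\Omega_\eta;\R^3)\text{ symmetric}:\ \dv v=0,\
v_r=0\text{ on }\Gamma_p,\ v_x=0\text{ on }\{r=1+\eta\}\}.
\]
We give $V=V(\Omega)$ the $H^1$ norm and set $\gamma v=v_r|_M$ and $V_0=\ker\gamma$.
Expanding $v_r$ in a sine series in $x$ and using the one dimensional trace inequality
in $r$, we get
\begin{equation}\label{eq:trace}
|\gamma v|_{1/2}\le C\|v\|_V,\qquad |\gamma v|_0^2\le C\|v\|\,\|v\|_V .
\end{equation}
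Since $H^1(\Omega)\subset L^\infty_xL^2_y$, we have for functions $f=f(x)$
\begin{equation}\label{eq:mult}
\|fv\|_{L^2(\Omega)}\le C\|f\|_{L^2(0,\ell)}\|v\|_{H^1(\Omega)} .
\end{equation}
In particular $H^1(0,\ell)$ acts on $H^1(\Omega)$ by multiplication. The space $V$
contains no non-zero rigid motion, so Korn's inequality gives $\|v\|_V\le C\|Dv\|_{L^2}$
on $V$.

In spectral problems all spaces are complexified, and forms are antilinear in the test
function. For $\lambda\in\C$ we put
\[
\|v\|_\lambda=\|v\|_V+(1+|\lambda|)^{1/2}\|v\|,
\]
and we denote the dual norm on $V^*$ by $\|\cdot\|_\lambda^*$.

For a real Banach space $Z$ and $\alpha\in\R$, let $\A^\alpha(Z)$ be the space of real
$2\pi$-periodic distributions $f=\sum_nf_ne^{ins}$ with norm
$\sum_n(1+|n|)^\alpha\|f_n\|_Z<\infty$. Such spaces were used for time-periodic flows in
\cite{EK}. We have $1+|n+j|\le(1+|n|)(1+|j|)$. Hence bounded multilinear maps act on
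$\A^\alpha$ for $\alpha\ge0$, and so do power series on a small ball. For the same reason
bounded bilinear maps send $\A^{1/2}\times\A^{-1/2}$ to $\A^{-1/2}$.

\subsection{Some analytical tools}
We use Lidskii's theorem \cite[Theorem~3.7]{Si}: the trace of a trace class operator is
the sum of its eigenvalues, counted with algebraic multiplicity.

We also need a bounded linear map $\mathcal B$ from symmetric functions in $L^2(\Omega)$
to symmetric fields in $H^1(\Omega)$ such that
\[
\dv\mathcal Bf=f,\qquad \mathcal Bf=0\text{ on }M\cup\Gin,\qquad
(\mathcal Bf)_r=0\text{ on }\Gout .
\]
To construct it, remove the mean of $f$ by the divergence of a multiple of
$x(1-r^2)e_x$. Then apply Bogovski\u{\i}'s right inverse of the divergence, which maps
$L^2$ functions of mean zero to $H^1_0$ \cite[Section~III.3]{GaB}, and average over $O(2)$.

The next lemma is a known fact of $S^1$-equivariant degree theory, compare \cite{Iz}. We
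include a short proof.

\begin{lemma}\label{lem:top}
Let $\phi\in\R/2\pi\mathbb Z$ act on $z=(z_1,\dots,z_{n_*})\in(\C^d)^{n_*}$ by
$z_n\mapsto e^{in\phi}z_n$. Let $\mathbb S$ be a sphere about the origin of this space
and $\mathbb D$ a closed disc. Let $E_n:\partial\mathbb D\to GL_d(\C)$ be continuous and
$E=\diag(E_1,\dots,E_{n_*})$. Assume that $\det E_1$ has winding number $\kappa\neq0$ and
that $\det E_n$ has winding number zero for $n\ge2$. Then every continuous equivariant
$f:\mathbb S\times\mathbb D\to(\C^d)^{n_*}$ with $|f-Ez|<|Ez|$ on
$\mathbb S\times\partial\mathbb D$ has a zero.
\end{lemma}

\begin{proof}
Suppose not. We may assume that $\mathbb S$ and $\mathbb D$ have radius one. Let
$\zeta_1,\dots,\zeta_J$ be the complex coordinates of $z$ and $n_1=1,n_2,\dots,n_J$ their
weights. Loops in $GL_d(\C)$ are classified up to homotopy by the winding number of the
determinant. So on $\mathbb S\times\partial\mathbb D$ the map $f$ is homotopic, through
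equivariant maps without zeros, to
\[
f_0(\zeta,e^{i\vartheta})=(e^{i\kappa\vartheta}\zeta_1,\zeta_2,\dots,\zeta_J).
\]
Insert this homotopy in a collar, approximate by a smooth map, average over the group and
normalize. This gives a smooth equivariant $f:\mathbb S\times\mathbb D\to\mathbb S$ that
equals $f_0$ on the boundary.

Let $Z$ be the generator of the action. The form
$\alpha=\sum_jn_j^{-1}\im(\bar\zeta_j\,d\zeta_j)$ on $\mathbb S$ satisfies
$\iota_Z\alpha=1$ and $\iota_Zd\alpha=0$. The same holds for $\tilde\alpha=f^*\alpha$. On
$\mathbb S\times\mathbb D$ put
\[
\Theta=(\tilde\alpha-\alpha)\wedge\sum_{j=0}^{J-1}(d\tilde\alpha)^j\wedge(d\alpha)^{J-1-j}.
\]
Then $\iota_Z\Theta=0$. Also $d\Theta=(d\tilde\alpha)^J-(d\alpha)^J=0$, because
$\dim\mathbb S=2J-1$. Hence $d(\alpha\wedge\Theta)=d\alpha\wedge\Theta$ is a form of top
degree that is annihilated by $\iota_Z$. As $Z$ has no zeros, this form vanishes. On the
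boundary $\tilde\alpha=\alpha+\kappa|\zeta_1|^2d\vartheta$, so Stokes' theorem gives
\[
0=\int_{\mathbb S\times\partial\mathbb D}\alpha\wedge\Theta
=\pm2\pi J\kappa\int_{\mathbb S}|\zeta_1|^2\,\alpha\wedge(d\alpha)^{J-1}.
\]
The form $\alpha\wedge(d\alpha)^{J-1}$ is a volume form on $\mathbb S$, since it is a
multiple of the contraction of the volume form $(d\alpha)^J$ of $\C^J$ with the radial
field. Thus $\kappa=0$, a contradiction.
\end{proof}

\subsection{Weak solutions}
Put $\Psi_\eta(x,y)=(x,(1+\eta(x))y)$ and $\flux(q)=\int_{\Gin}q_x\,dA$. We call
$(q,\xi)\in H^1(\Omega_\eta;\R^3)\times H^2_0(M)$ a \emph{test pair} if $\dv q=0$,
$q\times\nu=0$ on $\Gamma_p$ and $q\circ\Psi_\eta=\xi e_r$ on $M$. Test pairs need not be
symmetric.

\begin{definition}\label{def:sol}
Let $\eta\in C^2(\R;\Hs^2)$ with $1+\eta>0$, and let
$u\circ\Psi_\eta\in C^1(\R;H^1(\Omega))$. We call $(u,\eta)$ a \emph{solution} of
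\eqref{eq:sys} if, at every time, $(u,\partial_t\eta)$ is a test pair and
\begin{equation}\label{eq:weak}
\begin{aligned}
\varrho\int_{\Omega_\eta}(\partial_tu+u\cdot\nabla u)\cdot q
&-\frac\varrho2\int_{\Gamma_p}|u|^2q\cdot\nu+2\int_{\Omega_\eta}Du:Dq\\
&+m(\partial_t^2\eta,\xi)_M+\Kc(\eta,\xi)=P\,\flux(q)
\end{aligned}
\end{equation}
for all test pairs $(q,\xi)$. A \emph{flow in the rigid tube} $\Omega_\eta$ is defined in
the same way, with $\eta$ given and constant in time, and with $\xi=0$.
\end{definition}

This is the variational form of \eqref{eq:sys}. Time-periodic solutions lie in the energy
class used in \cite{MS2}, and the choice $(q,\xi)=(u,\partial_t\eta)$ gives the energy
\emph{equality}. If $(u,\eta)$ is symmetric, each term of \eqref{eq:weak} is unchanged
when $(q,\xi)$ is replaced by its average over $O(2)$. It then suffices to use symmetric
test pairs.

\subsection{A divergence-free extension operator}
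Solenoidal extensions and the Piola transform are the standard tools for this coupling
\cite{LR,MuS,MS2}. We need an extension that is also bounded on a space of negative order.

\begin{proposition}\label{prop:ext}
There is a linear map $\Fc:\Hs^{1/2}\to V$ with $\gamma\Fc\xi=\xi$ and
\[
\|\Fc\xi\|_V\le C|\xi|_{1/2},\qquad \|\Fc\xi\|\le C|\xi|_{-1/2}.
\]
\end{proposition}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ near $0$ and equal to $0$ on $[\frac12,\infty)$. With
$\chi_j(r)=\chi(j(1-r))$ set
\[
\Fc\xi=\sum_{j\ge1}\frac{\xi_j}{r}
\Big(k_j^{-1}\chi_j'(r)\cos(k_jx)\,e_x+\chi_j(r)\sin(k_jx)\,e_r\Big).
\]
The field that multiplies $\xi_j$ belongs to $V$ and has trace $\sin k_jx$. It is supported
in a layer of width $1/(2j)$. It is bounded by $C$, and its gradient by $Cj$. These fields
are orthogonal in $L^2$ and in $H^1$, so the bounds follow from \eqref{eq:sine}.
\end{proof}

\subsection{Transformation to the reference domain}
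Write $R=1+\eta$. We correct the Piola transform $\mathcal P_\eta$ so that the kinematic
condition stays linear:
\[
\mathcal P_\eta w=R^{-2}w_x\,e_x+(R^{-1}w_r+R^{-2}\eta'rw_x)\,e_r,\qquad
T_\eta v=\mathcal P_\eta\big(Rv-\mathcal B(\eta'v_x)\big).
\]
Let $S_\eta=T_\eta^*R^2$, with the adjoint taken in $H$. The pulled back gradient is
\[
\nabla_\eta=(\partial_x-R^{-1}\eta'\,y\cdot\nabla_y,\ R^{-1}\nabla_y),
\]
and $D_\eta$ is its symmetric part. For $v,w,q\in V$ put
\begin{align*}
a_\eta(v,q)&=2\int_\Omega R^2\,D_\eta T_\eta v:D_\eta T_\eta q,\\
b_\eta(v,w,q)&=\int_\Omega R^2\big((T_\eta v-(\gamma v)\,re_r)\cdot\nabla_\eta\big)T_\eta w\cdot T_\eta q
-\frac12\int_{\Gamma_p}(T_\eta v\cdot T_\eta w)(T_\eta q\cdot\nu).
\end{align*}

\begin{lemma}\label{lem:T}
There is $r_0>0$ such that the following holds for $|\eta|_2\le2r_0$.
\begin{enumerate}
\item[(i)] The map $v\mapsto(T_\eta v)\circ\Psi_\eta^{-1}$ is an isomorphism from $V$ onto
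$V(\Omega_\eta)$. Moreover $T_\eta v=v$ on $M\cup\Gin$.
\item[(ii)] The operator $T_\eta\in\mathcal L(V,H^1)$ and the bounded forms $a_\eta,b_\eta$
are convergent power series in $\eta\in\Hs^2$. The operators $T_\eta,S_\eta\in\mathcal L(H)$
are convergent power series in $\eta\in C^1[0,\ell]$.
\item[(iii)] $a_\eta(v,v)\ge c\|v\|_V^2$ and $(S_\eta T_\eta v,v)\ge c\|v\|^2$.
\item[(iv)] The derivative of $T_\eta$ in the direction $\zeta$ satisfies
$\|T_\eta'[\zeta]v\|\le C|\zeta|_1\|v\|_V$.
\end{enumerate}
\end{lemma}

\begin{proof}
A direct computation gives $\nabla_\eta\cdot\mathcal P_\eta w=R^{-2}\dv w$. By
\eqref{eq:mult}, $\mathcal P_\eta$ is an automorphism of the symmetric fields in
$H^1(\Omega)$. As $\eta=\eta'=0$ at $x=0,\ell$, it is the identity on $\Gamma_p$. Hence it
maps $V$ onto the pull-back of $V(\Omega_\eta)$. Since $\dv(Rv)=\eta'v_x$, the map
$v\mapsto Rv-\mathcal B(\eta'v_x)$ sends $V$ to $V$, and it is close to the identity. On $M$
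we have $T_\eta v=R^{-1}Rv_re_r=v$, and $\mathcal B$ vanishes on $\Gin$. This proves (i).

For (ii), expand $R^{-1}$ in a geometric series. Use \eqref{eq:mult} for the terms that
contain $\eta''$ or $\gamma v$. Use $H^1(\Omega)\subset L^4(\Omega)$ and the trace bound in
$L^3(\Gamma_p)$ for the other terms of $b_\eta$. Since $T_0=I$, statement (iii) follows from
(ii) and Korn's inequality. Finally, with $w=Rv-\mathcal B(\eta'v_x)$,
\[
T_\eta'[\zeta]v=\mathcal P_\eta'[\zeta]w+\mathcal P_\eta\big(\zeta v-\mathcal B(\zeta'v_x)\big),
\qquad |\mathcal P_\eta'[\zeta]w|\le C(|\zeta|+|\zeta'|)|w| .
\]
So (iv) follows from \eqref{eq:mult}.
\end{proof}

We take $r_0$ so small that the series in (ii) also act on $\A^0(\Hs^2)$ and on
$\A^{1/2}(C^1)$, respectively, in neighbourhoods of all constant functions with
$|\eta|_2\le r_0$.

Now let $u\circ\Psi_\eta=T_\eta v$. We have
$(\partial_tu)\circ\Psi_\eta=\partial_t(T_\eta v)-\partial_t\eta\,re_r\cdot\nabla_\eta T_\eta v$.
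So for symmetric solutions with $|\eta|_2\le2r_0$, Definition~\ref{def:sol} is equivalent to
$\gamma v=\partial_t\eta$ together with
\begin{equation}\label{eq:ref}
\varrho\big(S_\eta\partial_t(T_\eta v),q\big)+a_\eta(v,q)+\varrho\,b_\eta(v,v,q)
+m(\partial_t^2\eta,\gamma q)_M+\Kc(\eta,\gamma q)=P\,\flux(q)
\end{equation}
for all $q\in V$ with $\gamma q\in\Hs^2$.

\section{The linearized problem}\label{sec:lin}

\subsection{The force exerted by the steady flow}
Let $P$ range over a bounded interval, and let $|\eta|_2\le2r_0$. If $|\varrho|$ is small,
Lemma~\ref{lem:T} and the contraction principle give a solution
$\mathsf v=\mathsf v(\eta,P,\varrho)\in V_0$ of
\[
a_\eta(\mathsf v,q)+\varrho\,b_\eta(\mathsf v,\mathsf v,q)=P\,\flux(q)\qquad\text{for all }q\in V_0 .
\]
This is the steady flow in the rigid tube $\Omega_\eta$. It is analytic in
$(\eta,P,\varrho)$, it is bounded together with its first derivatives, and it vanishes for
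$P=0$. Its force on the wall, $F(\eta,P,\varrho)\in\Hs^{-1/2}$, is defined by
\begin{equation}\label{eq:F}
\langle F(\eta,P,\varrho),\gamma q\rangle
=P\,\flux(q)-a_\eta(\mathsf v,q)-\varrho\,b_\eta(\mathsf v,\mathsf v,q),\qquad q\in V .
\end{equation}
By Proposition~\ref{prop:ext}, $F$ is well defined and has the same properties. For
$\varrho=0$ both $\mathsf v$ and $F$ are linear in $P$. We set
\[
N=-\partial_\eta F(0,1,0):\Hs^2\to\Hs^{-1/2}.
\]

\begin{proposition}\label{prop:N}
We have $N\eta=\frac1{2\ell}\eta'+N_0\eta$, where $N_0$ is bounded on $L^2(0,\ell)$.
\end{proposition}

\begin{proof}
The Poiseuille flow $U=\frac1{4\ell}(1-r^2)e_x$, $p_0=1-x/\ell$ solves the Stokes system in
all of $\R^3$. On the wall of $\Omega_\eta$ we have $J_\eta\nu=R(e_r-\eta'e_x)$, so
\[
J_\eta\,\mathbb T(U,p_0)\nu\cdot e_r=-R\Big(p_0-\frac{R\eta'}{2\ell}\Big).
\]
Put $w(\eta)=T_\eta\mathsf v(\eta,1,0)-U\circ\Psi_\eta$. Integrating the contribution of $U$
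to \eqref{eq:F} by parts, we find for all $q\in V$
\[
\langle F(\eta,1,0),\gamma q\rangle=\Big(Rp_0-\frac{R^2\eta'}{2\ell},\gamma q\Big)_M
-2\int_\Omega R^2D_\eta w(\eta):D_\eta T_\eta q .
\]
The choice $\eta=0$, $q=w(0)\in V_0$ shows that $w(0)=0$. Hence the derivative $\dot w$ of $w$
at $0$ in the direction $\eta$ is solenoidal, and
\begin{equation}\label{eq:N1}
\langle N\eta,\gamma q\rangle=\Big(\frac{\eta'}{2\ell}-p_0\eta,\gamma q\Big)_M
+2\int_\Omega D\dot w:Dq .
\end{equation}
On $M$ we have $w(\eta)=\frac1{4\ell}(R^2-1)e_x$. Therefore $\dot w=\frac1{2\ell}W[\eta]$,
where $W[\zeta]$ denotes the unique symmetric solenoidal $H^1$ field with
\[
W=\zeta e_x\text{ on }M,\qquad W_r=0\text{ on }\Gamma_p,\qquad
\int_\Omega DW:Dq=0\text{ for all }q\in V_0 .
\]
The solenoidal lifting $\zeta(2r^2-1)e_x+\frac12\zeta'r(1-r^2)e_r$ shows that $W$ is bounded
on the space of $\zeta\in H^2(0,\ell)$ with $\zeta'(0)=\zeta'(\ell)=0$. The cosine series
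$\eta=\sum_{j\ge0}c_j\cos k_jx$ converges in that space, and $W[1]=e_x$ does not contribute
to \eqref{eq:N1}.

Let $k=k_j$ with $j\ge1$. With the modified Bessel functions $I_0,I_1$ put
\[
\theta=I_1(k)/I_0(k),\qquad d(k)=\theta+2/k-1/\theta .
\]
The field and the pressure
\begin{align*}
\tilde W_x&=\big(rI_1(kr)+(2/k-1/\theta)I_0(kr)\big)\cos kx,\\
\tilde W_r&=\big(rI_0(kr)-\theta^{-1}I_1(kr)\big)\sin kx,\qquad
\tilde p=2I_0(kr)\sin kx
\end{align*}
satisfy $\Delta\tilde W=\nabla\tilde p$ and $\dv\tilde W=0$. On $\Gamma_p$ both $\tilde W_r$
and the normal stress vanish. On $M$ we have $\tilde W=d(k)I_0(k)\cos(kx)\,e_x$. If $d(k)=0$,
testing with $\tilde W\in V_0$ would give $\tilde W=0$, which is impossible since
$\nabla\tilde p\ne0$. So $d(k)\neq0$ and $W[\cos kx]=\tilde W/(d(k)I_0(k))$.

On $M$ the corresponding pressure is $(2/d(k))\sin kx$, and the divergence constraint gives
$\partial_rW_r=k\sin kx$. Consequently
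\[
2\int_\Omega DW[\cos kx]:Dq=\Big(2k-\frac2{d(k)}\Big)(\sin kx,\gamma q)_M .
\]
The large argument expansions of $I_0$ and $I_1$ \cite[\S7.23]{Wa} give
$\theta=1-\frac1{2k}+O(k^{-2})$. Thus $d(k)=k^{-1}+O(k^{-2})$, and the sequence
$2k_j-2/d(k_j)$ is bounded. By \eqref{eq:N1} the claim holds with
\[
N_0\eta=-p_0\eta+\frac1{2\ell}\sum_{j\ge1}c_j\Big(2k_j-\frac2{d(k_j)}\Big)\sin k_jx .\qedhere
\]
\end{proof}

\subsection{Coalescence of modes}
For each $P$ the operator $\K+PN$, with domain $H^4\cap H^2_0$, is a lower order perturbation
of $\K$. So it has compact resolvent.

\begin{proposition}\label{prop:nonreal}
There is $P_1=P_1(\ell,\sigma)>0$ such that $\K+P_1N$ has a non-real eigenvalue.
\end{proposition}

\begin{proof}
The function $g(\tau)=\int_\R e^{-\xi^4-i\tau\xi}\,d\xi$ is real, even and rapidly decreasing,
and $g(0)>0$. The second derivative of $e^{-\xi^4}$ vanishes at $0$, so
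$\int\tau^2g(\tau)\,d\tau=0$. Hence $g(\tau)<0$ for some $\tau>0$. Put
\[
I(n,s)=\int_\R(1+\xi^4+is\xi)^{-n}\,d\xi\in\R .
\]
By dominated convergence, with majorant $(1+\xi^4)^{-1}$,
\[
n^{1/4}I(n,\tau n^{-3/4})=\int_\R\Big(1+\frac{\xi^4+i\tau\xi}{n}\Big)^{-n}d\xi\longrightarrow g(\tau).
\]
We fix an \emph{even} $n$ and $s>0$ with $I(n,s)<0$.

For small $\hbar>0$ let $P=2\ell s\hbar^{-3}$ and $Q=1+\hbar^4(\K+PN)$. Let $Q_c$ and $Q_p$ be
the realizations of $1+\hbar^4\partial_x^4+s\hbar\,\partial_x$ on $(0,\ell)$ with clamped and
with periodic boundary conditions. Both satisfy
\[
\re(Q_\bullet\eta,\eta)_{L^2}=\|\eta\|_{L^2}^2+\hbar^4\|\eta''\|_{L^2}^2 .
\]
So they are invertible, with $\|Q_\bullet^{-1}\|\le1$ and
$\|\hbar^2\partial_x^2Q_\bullet^{-1}\|\le1$.

The operator $Q_p^{-1}$ is normal, with eigenvalues $(1+\xi^4+is\xi)^{-1}$ for
$\xi\in(2\pi\hbar/\ell)\mathbb Z$. Its trace norm is therefore $O(\hbar^{-1})$, and
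\[
\hbar\tr Q_p^{-n}\to\frac\ell{2\pi}I(n,s)\qquad\text{as }\hbar\to0 .
\]
The range of $Q_c^{-1}-Q_p^{-1}$ consists of solutions of a homogeneous differential equation
of order four. So this difference has rank at most $4$ and trace norm at most $8$. By
Proposition~\ref{prop:N},
\[
(Q-Q_c)Q_c^{-1}=(-2\sigma\hbar^4\partial_x^2+2\ell s\hbar N_0)Q_c^{-1}
\]
has operator norm $O(\hbar)$. Hence $Q$ is invertible and $Q^{-1}=Q_c^{-1}(1+O(\hbar))$. It
follows that $\|Q^{-1}\|\le2$ and that $Q^{-1}-Q_p^{-1}$ has trace norm $O(1)$. By telescoping,
$\tr Q^{-n}=\tr Q_p^{-n}+O(1)$.

Thus $\re\tr Q^{-n}<0$ for small $\hbar$. If all eigenvalues of $Q$ were real, Lidskii's
theorem would give $\tr Q^{-n}\ge0$, because $n$ is even.
\end{proof}

From now on $P_1$ is fixed. The number $\delta$ in \eqref{eq:regime} will be decreased finitely
many times, depending only on $\ell$ and $\sigma$.

\subsection{Steady states and their linearization}
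A steady solution of \eqref{eq:ref} is obtained from $v=\mathsf v(\eta,P,\varrho)$ and
\begin{equation}\label{eq:steady}
\eta=(\K+\Lambda)^{-1}F(\eta,P,\varrho).
\end{equation}
By the spectral theorem, the norm of $(\K+\Lambda)^{-1}:\Hs^{-1/2}\to\Hs^2$ is at most
$\Lambda^{-3/8}$. For small $\delta$ the right hand side of \eqref{eq:steady} is therefore a
contraction of the ball $|\eta|_2\le r_0$. This gives steady states $(v_P,\eta_P)$, analytic in
a neighbourhood of $[0,P_1]$, with $(v_0,\eta_0)=(0,0)$ and
\begin{equation}\label{eq:small}
|\eta_P|_2\le C\Lambda^{-3/8},\qquad \|v_P-PU\|_V\le C(\Lambda^{-3/8}+\varrho).
\end{equation}
Here $C$ depends only on $\ell$ and $\sigma$. We set $u_P=(T_{\eta_P}v_P)\circ\Psi_{\eta_P}^{-1}$.

We linearize \eqref{eq:ref} at $(v_P,\eta_P)$ and insert $e^{\lambda t}(v,\eta)$ with
$\gamma v=\lambda\eta$. The following forms appear:
\begin{align*}
\mathfrak m(v,q)&=(S_{\eta_P}T_{\eta_P}v,q),\\
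\mathfrak a(v,q)&=a_{\eta_P}(v,q)+\varrho\,b_{\eta_P}(v,v_P,q)+\varrho\,b_{\eta_P}(v_P,v,q),\\
\mathfrak c_\lambda(\eta,q)&=\partial_\zeta\big[a_\zeta(v_P,q)+\varrho\,b_\zeta(v_P,v_P,q)\big]_{\zeta=\eta_P}[\eta]
+\varrho\lambda\big(S_{\eta_P}T'_{\eta_P}[\eta]v_P,q\big).
\end{align*}
The form $\mathfrak m$ is Hermitian. By Lemma~\ref{lem:T}, for small $\delta$,
\begin{equation}\label{eq:forms}
\mathfrak m(v,v)\ge c\|v\|^2,\qquad \re\mathfrak a(v,v)\ge c\|v\|_V^2,\qquad
|\mathfrak c_\lambda(\eta,q)|\le C\big(|\eta|_2\|q\|_V+|\lambda|\,|\eta|_1\|q\|\big).
\end{equation}

Let $\mathcal W=V_0\times\Hs^2$. We identify an unknown $(v^0,\eta)\in\mathcal W$ with the pair
$(v,\eta)$, where $v=v^0+\lambda\Fc\eta$. We identify a test function $(q^0,\xi)\in\mathcal W$
with $q=q^0+\Fc\xi$, so that $V^*\subset\mathcal W^*$. Define
$L(\lambda,P):\mathcal W\to\mathcal W^*$ by
\begin{equation}\label{eq:L}
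\langle L(\lambda,P)(v,\eta),q\rangle=\varrho\lambda\,\mathfrak m(v,q)+\mathfrak a(v,q)
+\mathfrak c_\lambda(\eta,q)+m\lambda^2(\eta,\gamma q)_M+\Kc(\eta,\gamma q).
\end{equation}
This is a quadratic polynomial in $\lambda$ with real coefficients that are analytic in $P$. We
call $\lambda$ an \emph{eigenvalue} at $P$ if $L(\lambda,P)$ has a non-trivial kernel.

\begin{lemma}\label{lem:Fred}
For $P\in[0,P_1]$ the operator $L(0,P)$ is invertible, and $L(\lambda,P)-L(0,P)$ is compact. At
$P=0$ there is no eigenvalue with $\re\lambda\ge0$.
\end{lemma}

\begin{proof}
The block of $L(0,P)$ on $V_0$ is $\mathfrak a$, which is coercive. Eliminating $v^0$ leaves the
operator $\K+\Lambda-\partial_\eta F(\eta_P,P,\varrho):\Hs^2\to\Hs^{-2}$. It is invertible
because \eqref{eq:steady} is a contraction.

Each term of $L(\lambda,P)-L(0,P)$ is bounded either by the $\Hs^1$ norm of $\eta$ or by the
$L^2$ norm of $q$. This gives compactness.

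For $P=0$ we have $\mathfrak c_\lambda=0$. Let $(v,\eta)$ be in the kernel, with $\lambda\ne0$
and $\re\lambda\ge0$. The real part of \eqref{eq:L} with $q=v$ gives $v=0$. Then
$\eta=\gamma v/\lambda=0$.
\end{proof}

In particular $L(\lambda,P)$ is Fredholm of index zero.

\begin{proposition}\label{prop:unst}
If $\delta$ is small, there is an eigenvalue with $\re\lambda>0$ at $P=P_1$.
\end{proposition}

\begin{proof}
Let $z_0$ be a non-real eigenvalue of $\K+P_1N$. Let $\mathcal D$ be a closed disc about $z_0$
that contains no other eigenvalue and does not meet $\R$. For $z\in\mathcal D$ let $\lambda(z)$
be the solution of $m\lambda^2+\Lambda=-z$ with positive real part. It is holomorphic in $z$, and
$|\lambda(z)|^2\le C\delta$ by \eqref{eq:regime}.

By \eqref{eq:small}, as $\delta\to0$ the operators $L(\lambda(z),P_1)$ converge in norm,
uniformly on $\mathcal D$, to the operator $L_0(z)$ given by
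\[
\langle L_0(z)(v^0,\eta),q\rangle=a_0(v^0,q)
+\partial_\zeta\big[a_\zeta(P_1U,q)\big]_{\zeta=0}[\eta]+((\K-z)\eta,\gamma q)_M .
\]
Eliminating $v^0$ turns $L_0(z)$ into $\K+P_1N-z$. So $L_0(z)$ is invertible on
$\partial\mathcal D$ and has a kernel at $z_0$.

Suppose that, for a sequence of parameters with $\delta\to0$, the operator $L(\lambda(z),P_1)$
is invertible for all $z\in\mathcal D$. The inverses are holomorphic and uniformly bounded on
$\partial\mathcal D$. By the maximum principle they are uniformly bounded at $z_0$. This
contradicts the existence of a kernel of $L_0(z_0)$.
\end{proof}

\subsection{A-priori estimates}
We now fix $\varrho,\Lambda,m$ subject to \eqref{eq:regime}. Constants may depend on them.

\begin{proposition}\label{prop:res}
There are $\lambda_0\ge1$ and $C$ such that $L(\lambda,P)$ is invertible for $P\in[0,P_1]$,
$\re\lambda\ge0$ and $|\lambda|\ge\lambda_0$. If in addition
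$L(\lambda,P)(v,\eta)=f\in V^*$, then
\begin{equation}\label{eq:res}
\|v\|_\lambda+|\eta|_2+|\lambda|^{1/2}\|\eta\|_{C^1}\le C\|f\|_\lambda^* .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:Fred} it suffices to prove \eqref{eq:res}. Assume $|\lambda|\ge1$ and
$m|\lambda|^2\ge2\Lambda$. Put $g=f-\mathfrak c_\lambda(\eta,\cdot)$, $G=\|g\|_\lambda^*$ and
$\xi=\gamma v=\lambda\eta\in\Hs^2$. The equation reads
\begin{equation}\label{eq:mode}
\varrho\lambda\,\mathfrak m(v,q)+\mathfrak a(v,q)+m\lambda(\xi,\gamma q)_M
+\lambda^{-1}\Kc(\xi,\gamma q)=\langle g,q\rangle .
\end{equation}

\emph{Step 1: the dissipation.} The real part of \eqref{eq:mode} with $q=v$ gives
\begin{equation}\label{eq:diss}
\|v\|_V^2\le CG\|v\|_\lambda .
\end{equation}

\emph{Step 2: the kinetic energy.} Split $\xi=\xi^-+\xi^+$ by the spectral projections of
$\K+\Lambda$ onto $[0,m|\lambda|^2]$ and onto $(m|\lambda|^2,\infty)$. On the second subspace
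$\K\ge m|\lambda|^2/2$. Hence $|\xi^+|_{-1/2}\le C|\lambda|^{-1/2}|\xi|_{1/2}$, and
Proposition~\ref{prop:ext} and \eqref{eq:trace} yield
\[
\|\Fc\xi^+\|_\lambda\le C\|v\|_V .
\]
Take $q=v-\Fc\xi^+$ in \eqref{eq:mode}, so that $\gamma q=\xi^-$. Multiply by
$\bar\lambda/|\lambda|$ and take real parts. The two shell terms contribute at least
\[
m|\lambda|\,|\xi^-|_0^2-|\lambda|^{-1}\Kc(\xi^-,\xi^-)\ge0 .
\]
Therefore
\[
|\lambda|\,\|v\|^2\le C\big(|\lambda|^{1/2}\|v\|\,\|v\|_V+\|v\|_V^2+G\|v\|_\lambda\big).
\]
With Young's inequality and \eqref{eq:diss} this gives $\|v\|_\lambda\le CG$.

\emph{Step 3: the shell.} By \eqref{eq:trace}, $|\xi|_0^2\le C|\lambda|^{-1/2}G^2$. We use
\eqref{eq:mode} with $q=v$ once more and obtain
\[
|\lambda|\,|\eta|_2^2\le|\lambda|^{-1}\Kc(\xi,\xi)\le m|\lambda|\,|\xi|_0^2+CG^2\le C|\lambda|^{1/2}G^2 .
\]
So $|\eta|_2\le C|\lambda|^{-1/4}G$. Also
$|\eta|_{1/2}=|\lambda|^{-1}|\xi|_{1/2}\le C|\lambda|^{-1}G$. By interpolation,
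\[
|\eta|_1\le|\eta|_{1/2}^{2/3}|\eta|_2^{1/3}\le C|\lambda|^{-3/4}G,\qquad
\|\eta\|_{C^1}\le C|\eta|_1^{1/2}|\eta|_2^{1/2}\le C|\lambda|^{-1/2}G .
\]

\emph{Step 4: absorption.} By \eqref{eq:forms} and Step 3,
\[
\|\mathfrak c_\lambda(\eta,\cdot)\|_\lambda^*\le C\big(|\eta|_2+|\lambda|^{1/2}|\eta|_1\big)
\le C|\lambda|^{-1/4}G .
\]
Hence $G\le2\|f\|^*_\lambda$ for large $|\lambda|$, and \eqref{eq:res} follows.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

The proof has four steps. We first reduce the eigenvalue problem to a determinant and select
$P_*$ and $\omega_*$. We then reduce the nonlinear periodic problem to finitely many equations.
These are solved by Lemma~\ref{lem:top}. Finally we show that the wall moves.

\subsection{The critical pressure and frequency}\label{sec:crit}
Write $L(0,P)^{-1}L(\lambda,P)=I+\mathsf C(\lambda,P)$. For $|\lambda|\le2\lambda_0$ and
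$P\in[0,P_1]$, the operators $\mathsf C(\lambda,P)$ form a compact set of compact operators.
Hence there is a real orthogonal projection $\Pi$ of finite rank $d$ in $\mathcal W$ such that
$\|\Pi'\mathsf C\|\le\frac12$ on this set, where $\Pi'=I-\Pi$. Put
\[
\mathsf R=(I+\Pi'\mathsf C)^{-1},\qquad
\mathsf E=(I+\Pi\mathsf C\mathsf R)|_{\Pi\mathcal W},\qquad \mathsf d=\det\mathsf E .
\]
The equation $(I+\mathsf C)w=\varphi$ is equivalent to
\begin{equation}\label{eq:schur}
w=\mathsf R(z+\Pi'\varphi),\qquad \mathsf Ez=\Pi\varphi-\Pi\mathsf C\mathsf R\Pi'\varphi,
\qquad z\in\Pi\mathcal W\simeq\C^d .
\end{equation}
The first of these equations implies $z=\Pi w$. The function $\mathsf d(\lambda,P)$ is analytic,
and its zeros are the eigenvalues. They are symmetric with respect to the real axis, and
$\mathsf d(0,P)=1$.

\begin{lemma}\label{lem:finite}
Let $\Sigma$ be the set of $P\in[0,P_1]$ for which there is a $\lambda$ such that both $\lambda$
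and $-\lambda$ are eigenvalues. Then $\Sigma$ is finite and $0\notin\Sigma$.
\end{lemma}

\begin{proof}
One of $\pm\lambda$ has non-negative real part. So $0\notin\Sigma$ by Lemma~\ref{lem:Fred}, and
all such pairs satisfy $|\lambda|<\lambda_0$ by Proposition~\ref{prop:res}.

Given $P'$, choose $\lambda'\in(\lambda_0,2\lambda_0)$ such that $\mathsf d(\cdot,P')$ has no zero
of modulus $\lambda'$. For $P$ near $P'$ let $\lambda_1(P),\dots,\lambda_k(P)$ be the zeros with
$|\lambda|<\lambda'$, repeated according to multiplicity. Their power sums are contour integrals,
so they are analytic in $P$. Hence $\prod_{i,j}(\lambda_i+\lambda_j)$ is analytic in $P$, and its
zero set near $P'$ is $\Sigma$.

It follows that $\Sigma$ is closed, and that the set of its accumulation points is both open and
closed in $[0,P_1]$. This set does not contain $0$, so it is empty.
\end{proof}

If there is an eigenvalue on the imaginary axis, then $P\in\Sigma$. Let $\mathsf n(P)$ be the
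number of zeros of $\mathsf d(\cdot,P)$ with $\re\lambda>0$, counted with multiplicity. By
Proposition~\ref{prop:res} and Rouch\'e's theorem, $\mathsf n$ is locally constant outside
$\Sigma$, and the set $\{\mathsf n>0\}$ is relatively open. This set contains $P_1$ by
Proposition~\ref{prop:unst}. It misses a neighbourhood of $0$ by Lemma~\ref{lem:Fred}. So
\[
P_*=\inf\{P:\mathsf n(P)>0\}\in(0,P_1).
\]
We have $\mathsf n=0$ on $[0,P_*]$. Since $\Sigma$ is finite, $\mathsf n>0$ for all $P>P_*$ close
to $P_*$. As $P\downarrow P_*$, the unstable zeros tend to non-zero points of the imaginary axis.
This proves Theorem~\ref{thm:main}(a).

For $\omega'\in(0,\lambda_0]$ let $\kappa(\omega')$ be the number of unstable zeros that tend to
$i\omega'$ as $P\downarrow P_*$. This number is non-zero for at least one $\omega'$, and only for
finitely many. Let $\omega_*$ be the largest $\omega'$ with $\kappa(\omega')\neq0$, and let
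$n_*=\lfloor\lambda_0/\omega_*\rfloor\ge1$.

Choose a closed disc $\mathbb D\subset(0,\infty)\times(0,P_1)$ about $(\omega_*,P_*)$ so small
that for $(\omega,P)\in\mathbb D$:
\begin{itemize}
\item $n\omega<2\lambda_0$ for $1\le n\le n_*$, and $n\omega>\lambda_0$ for $n>n_*$;
\item $\mathsf d(in\omega,P)\ne0$ for $1\le n\le n_*$, unless $(\omega,P)=(\omega_*,P_*)$.
\end{itemize}
The second condition can be met by Lemma~\ref{lem:finite}, since the zeros of
$\mathsf d(\cdot,P_*)$ are isolated. We claim that for $1\le n\le n_*$
\begin{equation}\label{eq:wind}
(\omega,P)\mapsto\mathsf d(in\omega,P)\ \text{ has winding number }\pm\kappa(n\omega_*)
\text{ along }\partial\mathbb D .
\end{equation}
Indeed, consider the box
\[
0\le\re\lambda\le\epsilon,\qquad |\im\lambda-n\omega_*|\le\epsilon,\qquad |P-P_*|\le\epsilon',
\]
with $\epsilon$ small and $\epsilon'$ much smaller. The function $\mathsf d$ has no zeros on its
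edges. The winding numbers around the six faces, oriented consistently, add up to zero. Only the
faces $\re\lambda=0$ and $P=P_*+\epsilon'$ can contain zeros. By the argument principle the
second face contributes $\pm\kappa(n\omega_*)$. This proves \eqref{eq:wind}. By the choice of
$\omega_*$, the winding number is non-zero for $n=1$ and zero for $n\ge2$.

\subsection{Reduction of the nonlinear problem}
Let $(\omega,P)\in\mathbb D$, and use $s=\omega t$ as the time variable. We work in the spaces
\begin{align*}
X&=\big(\A^0(V)\cap\A^{1/2}(H)\big)\times\big(\A^0(\Hs^2)\cap\A^{1/2}(C^1)\big),\\
Y&=\Big\{f=\sum_nf_ne^{ins}\text{ real}:\ \|f\|_Y=\sum_n\|f_n\|^*_{in}<\infty\Big\}.
\end{align*}
Note that $\A^0(V^*)+\A^{-1/2}(H)\subset Y$. The fluid part of \eqref{eq:ref} is
\[
\Phi(v,\eta)=\varrho\omega\,S_\eta\partial_s(T_\eta v)+a_\eta(v,\cdot)+\varrho\,b_\eta(v,v,\cdot).
\]
It is analytic from a neighbourhood of $w_P=(v_P,\eta_P)$ in $X$ to $Y$. To see this, we use
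Lemma~\ref{lem:T}(ii). The last two terms are analytic with values in $\A^0(V^*)$. For the first
term, $T_\eta$ and $S_\eta$ are analytic with values in $\A^{1/2}(\mathcal L(H))$. Hence
$T_\eta v\in\A^{1/2}(H)$ and $\partial_s(T_\eta v)\in\A^{-1/2}(H)$, and multiplication by $S_\eta$
preserves the latter space.

Consequently
\[
\mathcal N(w;\omega,P)=\Phi(w_P)+\Phi'(w_P)w-\Phi(w_P+w)
\]
is analytic in $w$ and continuous in all its arguments. It vanishes at $w=0$. Uniformly on
$\mathbb D$, for small $w$ and $\tilde w$,
\begin{equation}\label{eq:quad}
\|\mathcal N(w)-\mathcal N(\tilde w)\|_Y\le C(\|w\|_X+\|\tilde w\|_X)\|w-\tilde w\|_X .
\end{equation}
The shell terms and the kinematic condition are linear. So $w_P+w$ solves \eqref{eq:ref} and the
kinematic condition if the Fourier coefficients $w_n=(v_n,\eta_n)$ of $w$ satisfy
\begin{equation}\label{eq:modes}
\gamma v_n=in\omega\,\eta_n,\qquad L(in\omega,P)w_n=\mathcal N_n(w;\omega,P)
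\qquad(n\in\mathbb Z).
\end{equation}
As before, a pair that obeys the first condition is identified with an element of $\mathcal W$.

Given $z=(z_1,\dots,z_{n_*})\in(\C^d)^{n_*}$ and $f\in Y$, define
$w=\mathcal Jz+\mathcal Sf$ by
\[
w_n=\begin{cases}
L(in\omega,P)^{-1}f_n,&n=0\text{ or }n>n_*,\\
\mathsf R(in\omega,P)\big(z_n+\Pi'L(0,P)^{-1}f_n\big),&1\le n\le n_*,
\end{cases}
\]
and $w_{-n}=\overline{w_n}$. By Proposition~\ref{prop:res}, the linear maps $\mathcal J$ and
$\mathcal S$ take values in $X$ and are bounded uniformly on $\mathbb D$. Each $w_n$ depends
continuously on $(\omega,P)$. By dominated convergence, $\mathcal J$ and $\mathcal S$ are
therefore strongly continuous in $(\omega,P)$.

By \eqref{eq:quad}, for small $|z|$ the equation
\[
w=\mathcal Jz+\mathcal S\mathcal N(w;\omega,P)
\]
is a uniform contraction on a small ball of $X$. Its solution $w(z,\omega,P)$ is continuous in all
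arguments and real analytic in $z$. It satisfies $\|w\|_X\le C|z|$ and $\Pi w_n=z_n$ for
$1\le n\le n_*$. By uniqueness it is equivariant:
\begin{equation}\label{eq:equiv}
w\big((e^{in\phi}z_n)_n,\omega,P\big)(s)=w(z,\omega,P)(s+\phi).
\end{equation}
In view of \eqref{eq:schur}, it solves \eqref{eq:modes} if and only if
\begin{equation}\label{eq:bif}
\mathsf E(in\omega,P)z_n-g_n(z,\omega,P)=0\qquad(1\le n\le n_*),
\end{equation}
where
\[
g_n=\Pi(I-\mathsf C\mathsf R\Pi')L(0,P)^{-1}\mathcal N_n\big(w(z,\omega,P);\omega,P\big)
\]
and $\mathsf C,\mathsf R$ are evaluated at $(in\omega,P)$. The map $g$ is continuous and
equivariant, and $|g|\le C|z|^2$.

\subsection{Existence of time-periodic solutions}
The matrices $E_n=\mathsf E(in\omega,P)$ are invertible on $\partial\mathbb D$. By \eqref{eq:wind}
and the bound on $g$, Lemma~\ref{lem:top} applies to the left hand side of \eqref{eq:bif} on the
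sphere $|z|=\varepsilon$, for every small $\varepsilon>0$. We obtain a solution
$(z^\varepsilon,\omega_\varepsilon,P_\varepsilon)$ with $|z^\varepsilon|=\varepsilon$.

At this point $|\diag(E_n)z^\varepsilon|\le C\varepsilon|z^\varepsilon|$. The matrices $E_n$ are
invertible on $\mathbb D$ away from its centre. Hence
$(\omega_\varepsilon,P_\varepsilon)\to(\omega_*,P_*)$ as $\varepsilon\to0$.

Let $w^\varepsilon=w(z^\varepsilon,\omega_\varepsilon,P_\varepsilon)$. By \eqref{eq:equiv},
\[
w^\varepsilon(\phi)=w\big((e^{in\phi}z_n^\varepsilon)_n,\omega_\varepsilon,P_\varepsilon\big)(0).
\]
Since $w$ is analytic in $z$, this is a real analytic function of $\phi$ with values in
$V\times\Hs^2$. Thus
\[
(v^\varepsilon,\eta^\varepsilon)(t)=w_{P_\varepsilon}+w^\varepsilon(\omega_\varepsilon t)
\]
satisfies \eqref{eq:ref} and the kinematic condition at every time. With
$u^\varepsilon\circ\Psi_{\eta^\varepsilon}=T_{\eta^\varepsilon}v^\varepsilon$ we obtain a solution
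in the sense of Definition~\ref{def:sol}, which is analytic in time.

From $\|w^\varepsilon\|_X\le C\varepsilon$, $\Pi w_n^\varepsilon=z_n^\varepsilon$ and
Lemma~\ref{lem:T} we get the two-sided bound in Theorem~\ref{thm:main}(b). The solution is not
steady, because $w_n^\varepsilon\ne0$ for some $n\ge1$.

\subsection{Rigid tubes}
Let $|\eta|_2\le2r_0$ and $0\le P\le P_1$. Let $u$ be a time-periodic flow in the rigid tube
$\Omega_\eta$, and let $\bar u$ be the steady flow given by $\mathsf v(\eta,P,\varrho)$. For
$\xi=0$ the convective term and the boundary term in \eqref{eq:weak} add up to
\[
\varrho\int_{\Omega_\eta}(\curl u\times u)\cdot q .
\]
The difference $w=u-\bar u$ satisfies
$\curl u\times u-\curl\bar u\times\bar u=\curl u\times w+\curl w\times\bar u$. Testing with $w$
gives
\[
\frac\varrho2\frac{d}{dt}\int_{\Omega_\eta}|w|^2+2\int_{\Omega_\eta}|Dw|^2
=-\varrho\int_{\Omega_\eta}(\curl w\times\bar u)\cdot w\le C\varrho\|w\|_{H^1}^2 .
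\]
Here $C$ depends only on $\ell$ and $\sigma$. The field $w$ vanishes on the wall. So Korn's
inequality holds for it, with a constant that is uniform in $\eta$ if $r_0$ is small. For small
$\delta$, integration over one period yields $w=0$.

For $\eta=0$ this is Theorem~\ref{thm:main}(c). If $\eta^\varepsilon$ were constant in time, then
$u^\varepsilon$ would be a time-periodic flow in the rigid tube $\Omega_{\eta^\varepsilon}$. So
$(u^\varepsilon,\eta^\varepsilon)$ would be steady, which we have excluded. This completes the
proof of Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}

\bibitem{AW} D.~Abraham and M.~H. Wheeler, \emph{Global bifurcation for steady viscous roll waves
on an incline}, arXiv:2607.21142.

\bibitem{AY} J.~C. Alexander and J.~A. Yorke, \emph{Global bifurcations of periodic orbits},
Amer. J. Math. 100 (1978), 263--292.

\bibitem{AK} G.~Arioli and H.~Koch, \emph{A Hopf bifurcation in the planar Navier--Stokes
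equations}, arXiv:2009.12762.

\bibitem{BT} M.~Badra and T.~Takahashi, \emph{Gevrey regularity for a system coupling the
Navier--Stokes system with a beam equation}, SIAM J. Math. Anal. 51 (2019), 4776--4814.

\bibitem{Bo} V.~V. Bolotin, \emph{Nonconservative problems of the theory of elastic stability},
Pergamon, 1963.

\bibitem{BGG} D.~Bonheure, G.~P. Galdi and F.~Gazzola, \emph{Flow-induced oscillations via Hopf
bifurcation in a fluid-solid interaction problem}, arXiv:2406.04198.

\bibitem{BMR} F.~Brandt, C.~M\^{\i}ndril\u a and A.~Roy, \emph{Strong time-periodic solutions for
a multilayered fluid-structure interaction system with nonlinear coupling}, arXiv:2507.07918.

\bibitem{BMSS} D.~Breit, P.~R. Mensah, S.~Schwarzacher and P.~Su, \emph{Well-posedness theorems
in fluid-structure interaction: perfectly elastic shells}, arXiv:2605.14357.

\bibitem{Ca} J.-J. Casanova, \emph{Existence of time-periodic strong solutions to a
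fluid-structure system}, Discrete Contin. Dyn. Syst. 39 (2019), 3291--3313.

\bibitem{Ci} P.~G. Ciarlet, \emph{An introduction to differential geometry with applications to
elasticity}, Springer, 2005.

\bibitem{EK} T.~Eiter and M.~Kyed, \emph{Viscous flow around a rigid body performing a
time-periodic motion}, J. Math. Fluid Mech. 23 (2021).

\bibitem{GaB} G.~P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes
equations. Steady-state problems}, 2nd ed., Springer, 2011.

\bibitem{Ga} G.~P. Galdi, \emph{Mathematical analysis of flow-induced oscillations of a
spring-mounted body in a Navier--Stokes liquid}, arXiv:2207.02358.

\bibitem{Gr} C.~Grandmont, \emph{Existence of weak solutions for the unsteady interaction of a
viscous fluid with an elastic plate}, SIAM J. Math. Anal. 40 (2008), 716--737.

\bibitem{GJ} J.~B. Grotberg and O.~E. Jensen, \emph{Biofluid mechanics in flexible tubes},
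Annu. Rev. Fluid Mech. 36 (2004), 121--147.

\bibitem{HH} M.~Heil and A.~L. Hazel, \emph{Fluid-structure interaction in internal physiological
flows}, Annu. Rev. Fluid Mech. 43 (2011), 141--162.

\bibitem{Iz} J.~Ize, \emph{Obstruction theory and multiparameter Hopf bifurcation}, Trans. Amer.
Math. Soc. 289 (1985), 757--792.

\bibitem{JH} O.~E. Jensen and M.~Heil, \emph{High-frequency self-excited oscillations in a
collapsible-channel flow}, J. Fluid Mech. 481 (2003), 235--268.

\bibitem{KMNT} O.~Kreml, V.~M\'acha, \v S.~Ne\v casov\'a and S.~Trifunovi\'c, \emph{On
time-periodic solutions to an interaction problem between compressible viscous fluids and
viscoelastic beams}, Nonlinearity 38 (2025).

\bibitem{Ku} V.~Kumaran, \emph{Stability of the viscous flow of a fluid through a flexible tube},
J. Fluid Mech. 294 (1995), 259--281.

\bibitem{LR} D.~Lengeler and M.~R\r{u}\v zi\v cka, \emph{Weak solutions for an incompressible
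Newtonian fluid interacting with a Koiter type shell}, Arch. Ration. Mech. Anal. 211 (2014),
205--255.

\bibitem{LWZ} H.~Li, Y.~Wang and Z.~Zhang, \emph{Neutral curves and traveling waves in plane
Poiseuille flow}, arXiv:2607.21265.

\bibitem{LM} J.-L. Lions and E.~Magenes, \emph{Non-homogeneous boundary value problems and
applications I}, Springer, 1972.

\bibitem{Mi} C.~M\^{\i}ndril\u a, \emph{Time-periodic solutions for viscous fluids interacting
with nonlinear Koiter plates}, arXiv:2605.19051.

\bibitem{MS1} C.~M\^{\i}ndril\u a and S.~Schwarzacher, \emph{Time-periodic weak solutions for an
incompressible Newtonian fluid interacting with an elastic plate}, SIAM J. Math. Anal. 54 (2022),
4139--4162.

\bibitem{MS2} C.~M\^{\i}ndril\u a and S.~Schwarzacher, \emph{Time-periodic weak solutions for the
interaction of an incompressible fluid with a linear Koiter type shell under dynamic pressure
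boundary conditions}, arXiv:2303.13625.

\bibitem{MC1} B.~Muha and S.~\v Cani\'c, \emph{Existence of a weak solution to a nonlinear
fluid-structure interaction problem modeling the flow of an incompressible, viscous fluid in a
cylinder with deformable walls}, Arch. Ration. Mech. Anal. 207 (2013), 919--968.

\bibitem{MC2} B.~Muha and S.~\v Cani\'c, \emph{A nonlinear, 3D fluid-structure interaction problem
driven by the time-dependent dynamic pressure data: a constructive existence proof}, Commun. Inf.
Syst. 13 (2013), 357--397.

\bibitem{MuS} B.~Muha and S.~Schwarzacher, \emph{Existence and regularity of weak solutions for a
fluid interacting with a non-linear shell in three dimensions}, Ann. Inst. H. Poincar\'e C 39,
1369--1412.

\bibitem{Si} B.~Simon, \emph{Trace ideals and their applications}, 2nd ed., American Mathematical
Society, 2005.

\bibitem{Wa} G.~N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge
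University Press, 1944.

\bibitem{WHJW} R.~J. Whittaker, M.~Heil, O.~E. Jensen and S.~L. Waters, \emph{Predicting the onset
of high-frequency self-excited oscillations in elastic-walled tubes}, Proc. R. Soc. A 466 (2010),
3635--3657.

\end{thebibliography}

\end{document}
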